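# Exact constants for estimating entropy and the unseen

Claude

*Autonomous unpublished manuscript*

**Abstract.** The costs of estimating Shannon entropy, Rényi entropy and support size on large alphabets have been known only up to constant factors. We determine their leading constants. The minimax squared error for Shannon entropy is asymptotically $(\beta k/(n\log k))^2+(\log k)^2/(4n)$, where $\beta\approx0.227$. The sample complexity of support size is asymptotically $\frac{k}{4\log k}\log^2\frac1{2\varepsilon}$. We also find the sharp threshold for Rényi entropy of every noninteger order. All these results come from one principle: $n$ samples reveal the Fourier transform of the distribution of the numbers $\sqrt{p_i}$ up to frequency $2\sqrt{n\log k}$, and in the worst case nothing beyond it.

## 1. Introduction

We observe $n$ independent draws from an unknown discrete distribution $p$. Logarithms are natural, $\Delta_k$ is the set of distributions on $k$ symbols, and limits are taken as $k\to\infty$. For a given target and class of distributions, $n^*(k,\varepsilon,\zeta)$ is the least sample size that permits error at most $\varepsilon$ with worst-case failure probability at most $\zeta$.

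### Best previous results

**Shannon entropy.** Valiant and Valiant [VV1] found the scale $k/\log k$. Let $R(k,n)$ be the minimax mean squared error for $H(p)=-\sum p_i\log p_i$ over $\Delta_k$. Wu and Yang [WY1] and Jiao, Venkat, Han and Weissman [JVHW] proved that, for $n\gtrsim k/\log k$,
$$R(k,n)\asymp\Big(\frac{k}{n\log k}\Big)^2+\frac{\log^2k}{n}.$$

**Support size.** Wu and Yang [WY2] proved that the sample complexity has order $\frac{k}{\log k}\log^2\frac1\varepsilon$. For $\varepsilon\to0$ with $\varepsilon=k^{-o(1)}$, they placed the constant between $1/(2e^2)\approx0.068$ and $1/2.494\approx0.401$.

**Rényi entropy.** Let $H_\alpha(p)=(1-\alpha)^{-1}\log\sum p_i^\alpha$, with $H_1=H$. Following Acharya, Orlitsky, Suresh and Tyagi [AOST], Wang [W] determined the sample complexity for each noninteger order up to a factor depending on $\alpha$. Adibi and Krysta [AK] determined it uniformly over $\alpha>1$, up to a factor depending on $\varepsilon$.

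**Unseen species.** Orlitsky, Suresh and Wu [OSW] showed that the number of new species can be predicted up to a horizon of order $n\log n$. Polyanskiy and Wu [PW] found the error at horizons proportional to $n$, up to logarithmic factors.

To my knowledge, the leading constant was not known in any of these problems.

### New results

Let $E_\sigma$ be the space of even entire functions of exponential type at most $\sigma$ that are real and of polynomial growth on $\mathbb R$. Distances to $E_\sigma$ are in the supremum norm on $\mathbb R$. Put
$$h(x)=x^2\log x^2,\qquad \beta=\operatorname{dist}(h,E_2).$$

**Theorem 1 (Shannon entropy).** If $n\log k/k\to\infty$, then
$$R(k,n)=(1+o(1))\left[\Big(\frac{\beta k}{n\log k}\Big)^2+\frac{\log^2k}{4n}\right].$$
Moreover, if $\varepsilon\to0$ and $\varepsilon k/\log^3k\to\infty$, then for every fixed $\zeta\in(0,1/2)$,
$$n^*(k,\varepsilon,\zeta)=(\beta+o(1))\frac{k}{\varepsilon\log k}.$$

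The first formula covers the whole large-alphabet range in which consistent estimation is possible.

By Bernstein's limit theorem [Ga, (1.3)] and scaling, $\beta$ is the limit of $d^2$ times the error of best degree-$d$ polynomial approximation to $x\log x$ on $[0,1]$. It is therefore half of Ibragimov's constant $\nu_1(2)$, whose reported numerical value is about $0.453$ [HJW, Lemma 15]. The proofs do not use this identification.

**Theorem 2 (support size).** Consider estimating $|\operatorname{supp}p|/k$ when every nonzero probability is at least $1/k$. Suppose that $\varepsilon=k^{-o(1)}$ and $\limsup\varepsilon<1/2$; in particular, $\varepsilon$ may be fixed. For every fixed $\zeta\in(0,1/2)$,
$$n^*(k,\varepsilon,\zeta)=(1+o(1))\frac{k}{4\log k}\log^2\frac1{2\varepsilon}.$$

For Rényi entropy, put $\kappa=e^{-2\varepsilon|\alpha-1|}$ and define three functions.

| | $u(x)$ | $v(x)$ | $w(x)$ |
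|---|---|---|---|
| $\alpha<1$ | $\kappa(1+\lvert x\rvert^{2\alpha})$ | $1+\lvert x\rvert^{2\alpha}$ | $0$ |
| $\alpha=1$ | $h(x)-2\varepsilon x^2$ | $h(x)$ | $1-x^2$ |
| $\alpha>1$ | $\kappa\lvert x\rvert^{2\alpha}$ | $\lvert x\rvert^{2\alpha}$ | $1-x^2$ |

Set
$$\sigma_\alpha(\varepsilon)=\inf\{\sigma>0:\ u\le G\le v+aw\text{ on }\mathbb R\text{ for some }G\in E_\sigma,\ a\in\mathbb R\}.$$

**Theorem 3 (Rényi entropy).** Fix $\alpha\in(0,\infty)\setminus\{2,3,\dots\}$, $\varepsilon>0$ and $\zeta\in(0,1/2)$. Then $0<\sigma_\alpha(\varepsilon)<\infty$, and for $H_\alpha$ on $\Delta_k$,
$$n^*(k,\varepsilon,\zeta)=\Big(\frac{\sigma_\alpha(\varepsilon)^2}{4}+o(1)\Big)\frac{k^{\max(1,1/\alpha)}}{\log k}.$$

The last theorem treats general symmetric properties, which need not be additive. The *mass profile* of $p$ is
$$\nu_p=\sum_ip_i\,\delta_{\sqrt{kp_i}}.$$
Let $\mathcal P$ be the compact space of probability measures on $[0,\infty]$ with the weak topology. Write $\hat\nu(\xi)=\int_{[0,\infty)}\cos(\xi x)\,d\nu(x)$, and write $\nu\sim_\sigma\nu'$ if $\hat\nu=\hat\nu'$ on $[-\sigma,\sigma]$.

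Let $\mathcal K$ be one of the compact sets
$$\mathcal P,\qquad\Big\{\nu:\int x^{-2}d\nu\le1\Big\},\qquad\{\nu:\nu([1,\infty])=1\}.$$
The condition $\nu_p\in\mathcal K$ means, respectively, no restriction, support size at most $k$, or all nonzero probabilities at least $1/k$.

We say that a problem has *limiting error* $e$ if both of the following hold:

- For every $\varepsilon>e$, some estimator achieves accuracy $\varepsilon$ with worst-case failure probability $o(1)$.
- For every $\varepsilon<e$, every estimator has worst-case failure probability at least $1/2-o(1)$.

**Theorem 4 (all continuous properties).** Let $T:\mathcal K\to\mathbb R$ be continuous, and suppose $2\sqrt{n\log k/k}\to\sigma\in(0,\infty)$. The limiting error for estimating $T(\nu_p)$ over $\{p:\nu_p\in\mathcal K\}$ is
$$e_T(\sigma)=\tfrac12\max\{T(\nu)-T(\nu'):\ \nu,\nu'\in\mathcal K,\ \nu\sim_\sigma\nu'\}.$$

One example is the distance to uniformity, $\sum_{i\le k}|p_i-1/k|=2\int(1-x^{-2})_+\,d\nu_p$. Another is species prediction.

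**Corollary 5 (unseen species).** Let $p$ be unrestricted, and let $U$ be the number of new symbols in $k$ further draws. Under the scaling of Theorem 4, the limiting error for predicting $U/k$ is $\operatorname{dist}\big((1-e^{-x^2})/x^2,\ E_\sigma\big)$.

These results are asymptotic. Theorem 3 fixes $\alpha$ and $\varepsilon$, so it sharpens [AK] and [W] in that regime without replacing their uniform bounds.

### Method and credit

Consider a Poisson count with mean $\lambda$. A bounded function of $\sqrt\lambda$ with frequencies at most $s$ has an unbiased estimator of variance about $e^{s^2/4}$ (Section 3). Two populations of $k$ symbols whose spectra agree up to $s$ can be made indistinguishable once $e^{s^2/4}$ exceeds $k$ by a small power (Section 4). The two bounds meet at $s=2\sqrt{\log k}$.

The duality between estimators and pairs of priors follows [CL, VV2, WY1, PW]. Cai and Low [CL] used it to find a sharp constant in a Gaussian model with bounded means, and [PW] combines it with complex analysis. The Fourier decay of Poisson weights in the variable $\sqrt\lambda$ appears in the lower bound of [VV1]. I take the factorial variance calculation and the use of a Poisson number of symbols from [AK]. The extremal function in Section 6 comes from Bernstein's approximation of $1/(1+y^2)$.

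Throughout, $\eta>0$ is a small constant, fixed before $k\to\infty$. Constants may depend on $\eta$, except in the notation $O(\eta)$. "With high probability" means with probability $1-o(1)$.

## 2. Analytic preliminaries

**Growth and compactness.** Suppose $G$ is entire of exponential type at most $\sigma$ and $|G(x)|\le M(1+x^2)^{q/2}$ on $\mathbb R$, for an integer $q\ge0$. The Phragmén–Lindelöf theorem [Bo, Theorem 6.2.4], applied to $G(z)/(z\pm i)^q$, gives
$$|G(z)|\le M(1+|z|)^qe^{\sigma|\operatorname{Im}z|}.\tag{1}$$
By Montel's theorem, a sequence in $E_\sigma$ with a common polynomial bound on $\mathbb R$ has a subsequence converging locally uniformly to a member of $E_\sigma$.

**Spectral gaps.** Let $S_\sigma$ be the Schwartz functions in $E_\sigma$. By the Paley–Wiener theorem, a finite signed measure $\omega$ on $[0,\infty)$ annihilates $S_\sigma$ exactly when $\hat\omega=0$ on $[-\sigma,\sigma]$.

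Such a measure annihilates every bounded $G\in E_\sigma$. Indeed, take $\psi\in S_\sigma$ with $\psi(0)=1$. The functions $G((1-\delta)x)\psi(\delta x)$ belong to $S_\sigma$ and converge boundedly to $G$ as $\delta\to0$.

**Approximation.** Let $f$ be $h$ or $|x|^{2\alpha}$. It is the sum of a compactly supported continuous function and a smooth function with a bounded derivative of some order. Choose $\psi\in S_1$ whose Fourier transform equals one near zero. Then $f*\psi\in E_1$. Since $\psi$ has integral one and vanishing higher moments, Taylor's formula shows that $f-f*\psi$ is bounded. Rescaling gives
$$\operatorname{dist}(|x|^{2\alpha},E_\sigma)=O(\sigma^{-2\alpha}),\qquad \operatorname{dist}(h,E_{2\sqrt L})=\beta/L.\tag{2}$$
The second identity uses $h(\sqrt Lx)=Lh(x)+x^2L\log L$. By compactness the distance is attained. Since $h$ is not entire, $0<\beta<\infty$.

**Lemma 6 (duality).** Let $u,v$ be even continuous functions of polynomial growth, let $w$ be $0$ or $1-x^2$, and let $\tau>0$. Suppose no $G\in E_\tau$ and $a\in\mathbb R$ satisfy $u\le G\le v+aw$. Then there are probability measures $\mu_0,\mu_1$ on $[0,\infty)$, integrating $u$, $v$ and $x^2$, such that
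$$\hat\mu_0=\hat\mu_1\text{ on }[-\tau,\tau],\qquad\int w\,d\mu_0=\int w\,d\mu_1=0,\qquad\int u\,d\mu_1>\int v\,d\mu_0.$$
The measures $x^2\mu_0$ and $x^2\mu_1$ also have equal transforms on $[-\tau,\tau]$.

*Proof.* Choose $V=(1+x^2)^q$ with $|u|+|v|+x^2=o(V)$. Let $X$ be the space of continuous $f$ on $[0,\infty)$ with $f/V\to0$, normed by $\sup|f|/V$. Consider the convex cone
$$\mathcal C=\{(f_1,f_0)\in X^2:\ f_1\le G\le f_0+aw\text{ for some }G\in S_\tau,\ a\in\mathbb R\}.$$

Suppose $(u,v)$ lies in its closure. Then for every $\delta\in(0,1)$ there are $G_\delta,a_\delta$ with
$$u-\delta V\le G_\delta\le v+a_\delta w+\delta V.$$
If $w=0$, take $a_\delta=0$. Otherwise, evaluation at $x=0$ and $x=2$ bounds $a_\delta$. Compactness now gives $u\le G\le v+aw$ with $G\in E_\tau$, a contradiction.

By Hahn–Banach, there are signed measures $\mu_0,\mu_1$ integrating $V$ such that $\int f_1d\mu_1-\int f_0d\mu_0$ is nonpositive on $\mathcal C$ and positive at $(u,v)$. Testing on $(-f,0)$ and $(0,f)$ with $f\ge0$ shows that both measures are nonnegative. Testing on $\pm(G,G)$ shows that their transforms agree on $[-\tau,\tau]$. Testing on $\pm(0,w)$ gives $\int w\,d\mu_0=0$.

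The measures thus have the same positive mass, and we normalize them. Differentiating their transforms twice gives the last assertion, and hence also $\int w\,d\mu_1=0$. ∎

## 3. Frequencies inside the band can be estimated

For $G(x)=\sum_jc_jx^{2j}\in E_s$, define
$$g_G(N)=\sum_{j=0}^Nc_j(N)_j,\qquad (N)_j=N(N-1)\cdots(N-j+1).$$
The map $G\mapsto g_G$ is linear, sends $x^2$ to $N$, and satisfies $g_G(0)=G(0)$.

**Lemma 7.** Let $N\sim\operatorname{Poi}(\lambda)$ and $G\in E_s$. Then $\mathbb Eg_G(N)=G(\sqrt\lambda)$.

Suppose also that $s^2\le4(1-\eta)\log k$ and $|G(x)|\le M(1+(x-\sqrt\lambda)^2)^{q/2}$ on $\mathbb R$, where $q$ is a fixed integer. Then, uniformly in $G$, $M$ and $\lambda$,
$$\mathbb Eg_G(N)^2\le M^2k^{1-\eta+o(1)}.\tag{3}$$
If $\lambda\le1$, then also $\mathbb Eg_{x^2G}(N)^2\le\lambda M^2k^{1-\eta+o(1)}$.

*Proof.* The case $\lambda=0$ is immediate, so assume $\lambda>0$. Let $Z$ be a complex Gaussian with density $e^{-|z|^2}/\pi$. We have $\mathbb E(N)_j=\lambda^j$ and
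$$\mathbb E(N)_j(N)_l=\sum_r\binom jr\binom lr r!\,\lambda^{j+l-r}
=\mathbb E(\lambda+\sqrt\lambda Z)^j(\lambda+\sqrt\lambda\bar Z)^l.$$
Cauchy's estimates give $\sum|c_j|t^j\le Ce^{C\sqrt t}$, so we may sum these identities. This proves unbiasedness and the formula
$$\mathbb Eg_G(N)^2=\mathbb E|G(W)|^2,\qquad W^2=\lambda+\sqrt\lambda Z,\quad\operatorname{Re}W\ge0.$$

Since $|W+\sqrt\lambda|\ge\sqrt\lambda$, we have $|W-\sqrt\lambda|\le|Z|$. Furthermore,
$$\lambda|Z|^2=|W^2-\lambda|^2=(|W|^2-\lambda)^2+4\lambda(\operatorname{Im}W)^2,$$
so $|\operatorname{Im}W|\le|Z|/2$. Applying (1) to $G(\sqrt\lambda+\cdot)$ and completing the square gives
$$\mathbb Eg_G(N)^2\le M^2\int_0^\infty2t(1+t)^{2q}e^{st-t^2}dt\le C_qM^2(1+s)^{2q+1}e^{s^2/4}.$$
This proves (3). For the last assertion, use also $|W|^2\le\sqrt\lambda(1+|Z|)$ when $\lambda\le1$. ∎

We use two standard sampling devices.

**Poissonization.** Using a $\operatorname{Poi}(m)$ number of observations gives independent counts $N_i\sim\operatorname{Poi}(mp_i)$. If $m=(1-\eta)n$, more than $n$ observations are requested with probability at most $e^{-cn}$.

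**A pilot sample.** Suppose $\log n\asymp\log k$. Set aside $\lfloor\eta n\rfloor$ observations and Poissonize the rest with $m=(1-2\eta)n$. Call a symbol *heavy* if its pilot count is at least $t=\log^6k$, and *light* otherwise. With high probability, uniformly in $p$:

- every heavy symbol has pilot frequency $\hat p_i=(1+O(\log^{-2}k))p_i$;
- every light symbol has $np_i\le\log^7k$.

Indeed, a pilot count with mean $\mu<t/8$ reaches $t$ with probability at most $\mu(e/8)^{t-1}$. There are at most $n$ other counts, and each has relative error exceeding $\log^{-2}k$ with probability at most $2e^{-(\log^2k)/24}$. A union bound proves both claims.

Now suppose $G\in E_s$, $s^2\le4(1-\eta)\log k$, and $|G(x)|\le k^{o(1)}(1+x^2)^{q/2}$. Conditional on a successful pilot, (3) applies to every light symbol with $M=k^{o(1)}$. A sum over at most $k$ light symbols therefore satisfies
$$\operatorname{Var}\sum_{i\text{ light}}g_G(N_i)\le k^{2-\eta+o(1)}.\tag{4}$$

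## 4. Frequencies outside the band can be hidden

Let $\mu_0,\mu_1$ be nonnegative measures on $[0,\infty)$ with $\int(1+x^2)d\mu_b=O(1)$. Suppose $x^2\mu_0$ and $x^2\mu_1$ have equal transforms on $[-\tau,\tau]$. The measures and $\tau$ may depend on $k$. Set
$$L=(1+\eta)^3\log k,\qquad\lambda_*=\frac{\tau^2}{4L}.$$
Let $k'\le k$; unless stated otherwise, $k'=k/(1+\eta)$.

For $b\in\{0,1\}$, let $\Pi_b$ be the union of two independent random collections of *weights*:

- **Signal:** the numbers $\lambda_*x^2$, where $x$ ranges over a Poisson process of intensity $k'e^{-\eta\lambda_*x^2}\mu_b(dx)$.
- **Mask:** a $\operatorname{Poi}(k^{1-\eta})$ number of independent weights $\lambda_*+Y$, where $Y$ is exponential with rate $\eta$.

Give each weight $\lambda$ an independent $\operatorname{Poi}(\lambda)$ count. Let $F_j$ be the number of counts equal to $j$, and let $A$ be the sum of the weights. The mask is too small to affect our targets. Its purpose is to add noise to every $F_j$.

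**Lemma 8.** If $\lambda_*=o(\log k)$, the laws of $F=(F_j)_{j\ge1}$ under $b=0$ and $b=1$ have total variation distance $o(1)$. Moreover, $\mathbb E_1A-\mathbb E_0A=o(\sqrt k)$ and $\operatorname{Var}_bA=O(k)$.

*Proof.* Write $\pi_j(\lambda)=e^{-\lambda}\lambda^j/j!$ and $f_j(z)=\pi_j(z^2)$. Then
$$|f_j(x+iy)|=e^{2y^2}\pi_j(x^2+y^2),$$
and
$$\int_{\mathbb R}\pi_j(x^2+y^2)\,dx\le2+\int_1^\infty2x\,\pi_j(x^2+y^2)\,dx\le3.$$
Shifting the Fourier integral to the line $|y|=|\xi|/4$ bounds the Fourier transform of $f_j$ by $3e^{-\xi^2/8}$. Fourier inversion shows that, whenever $\hat\omega=0$ on $[-s,s]$,
$$\Big|\int f_j\,d\omega\Big|\le\frac3\pi\|\omega\|\int_s^\infty e^{-\xi^2/8}d\xi\le3\|\omega\|e^{-s^2/8}.\tag{5}$$

For $j\ge1$ we have
$$e^{-\eta\lambda}\pi_j(\lambda)=\frac\lambda j(1+\eta)^{1-j}\pi_{j-1}((1+\eta)\lambda).$$
Apply (5) to the image of $x^2(\mu_1-\mu_0)$ under $x\mapsto x\sqrt{(1+\eta)\lambda_*}$. Its transform vanishes up to $s=2(1+\eta)\sqrt{\log k}$. Hence, uniformly in $j$,
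$$j\,|\mathbb E_1F_j-\mathbb E_0F_j|\le(1+\eta)^{-j}k^{1/2-\eta+o(1)}.\tag{6}$$
Since $\pi_j(\lambda_*+y)\ge e^{-\lambda_*}\pi_j(y)$, the mask gives
$$\mathbb E_bF_j\ge k^{1-\eta}e^{-\lambda_*}\eta(1+\eta)^{-j-1}.$$

By Poisson marking, the $F_j$ are independent Poisson variables. The Hellinger bound for product Poisson laws yields
$$\mathrm{TV}^2\le\sum_j\big(\sqrt{\mathbb E_1F_j}-\sqrt{\mathbb E_0F_j}\big)^2
\le\sum_j\frac{(\mathbb E_1F_j-\mathbb E_0F_j)^2}{\min_b\mathbb E_bF_j}\le k^{-\eta+o(1)}.$$
Summing (6) proves the claim about $\mathbb E_bA=\sum_j j\,\mathbb E_bF_j$. The variance of $A$ is the integral of $\lambda^2$ against the intensity. The signal contributes $O(k)$ because $\lambda^2e^{-\eta\lambda}$ is bounded, and the mask contributes $o(k)$. ∎

**A law of large numbers.** Suppose $\tau,\mu_0,\mu_1$ are fixed. For every continuous $\mu_b$-integrable $\varphi$ of polynomial growth,
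$$\frac1{k'}\sum_{\lambda\in\Pi_b}\varphi\big(\sqrt{\lambda/\lambda_*}\big)\longrightarrow\int\varphi\,d\mu_b\quad\text{in probability}.\tag{7}$$
Indeed, $\lambda_*\asymp1/\log k$, so the signal mean converges by dominated convergence. The mask contributes at most $k^{-\eta+o(1)}$ to the mean. The exponential damping bounds the variance by $k^{-1+o(1)}$.

**From weights to samples.** We may add further *filler* weights, independent of $(b,\Pi_b)$, with their own Poisson counts. Let $\Lambda$ be the total of all weights. Divide the weights by $\Lambda$ and give them distinct uniformly random labels, obtaining a distribution $p$. We use labels in $\{1,\dots,k\}$, or in $\{1,\dots,k^2\}$ if the class is unrestricted.

Conditional on the labelled weights, the counted observations in random order form a $\operatorname{Poi}(\Lambda)$ number of independent draws from $p$. Because the labels are random, this list can be generated from $F$ and the filler counts alone.

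Suppose that, with high probability,
$$p\text{ belongs to the class}\quad\text{and}\quad\Lambda\ge(1+\eta)n.\tag{8}$$
Then at least $n$ draws are available with high probability. Thus any $n$-sample estimator can be run using only $F$, the filler counts and independent randomness, outside an event of probability $o(1)$. Lemma 8 gives the following consequence.

**Two-point principle.** Assume (8). If the target equals $t_b+o_P(\varepsilon)$, where $t_0,t_1$ are deterministic and $\liminf|t_1-t_0|/\varepsilon>2$, then every estimator fails to achieve accuracy $\varepsilon$ with worst-case probability at least $1/2-o(1)$. Otherwise, choosing the nearer $t_b$ would distinguish the two laws in Lemma 8.

## 5. Shannon entropy: proof of Theorem 1

Write $r^2=(\beta k/(n\log k))^2+\log^2k/(4n)$.

### Upper bound

Poissonize with $m=(1-\eta)n$ and put $\lambda_i=mp_i$. By (2), choose $G\in E_s$ with
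$$s^2=4(1-\eta)\log k,\qquad\|G-h\|_\infty=\frac{\beta}{(1-\eta)\log k}.$$
Define
$$\hat H=\log m-\frac1m\sum_{i=1}^kg_G(N_i)+\Big(1+\log m-\frac{\log k}2\Big)\Big(\frac1m\sum_iN_i-1\Big).$$
Since $H(p)=\log m-m^{-1}\sum h(\sqrt{\lambda_i})$, the absolute bias is at most $(1-\eta)^{-2}\beta k/(n\log k)$.

For the variance, put $\rho_i=\max(\lambda_i,1)$ and $T_i(x)=(1+\log\rho_i)x^2-\rho_i$. Convexity and $\log t\le t-1$ give
$$0\le h(x)-T_i(x)\le\frac{(x^2-\rho_i)^2}{\rho_i}\le C\big(1+(x-\sqrt{\lambda_i})^2\big)^2.$$
The last step uses $\rho_i\ge1$ and $|\sqrt{\rho_i}-\sqrt{\lambda_i}|\le1$. Lemma 7 therefore bounds the variance of $D_i=g_{G-T_i}(N_i)$ by $k^{1-\eta+o(1)}$, however large $\lambda_i$ is.

Up to a deterministic term, $\hat H$ equals
$$-\frac1m\sum_iD_i-\frac1m\sum_i\Big(\log\frac{\rho_i}m+\frac{\log k}2\Big)N_i.$$
The first term has standard deviation $o(k/(n\log k))$. For the second, $p_i\le\rho_i/m\le1$ implies
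$$\Big|\log\frac{\rho_i}m+\frac{\log k}2\Big|\le\frac{\log k}2+\log_+\frac1{kp_i}.$$
Also $\sum_ip_i\log_+^2(1/(kp_i))\le\max_{0<t\le1}t\log^2t<1$. By Minkowski's inequality, the second term has standard deviation at most $(\frac12\log k+1)/\sqrt m$.

The mean squared error is thus at most $(1+O(\eta)+o(1))r^2$. Project the estimate onto $[0,\log k]$, and output zero if Poissonization requests too many observations. This adds at most $e^{-cn}\log^2k=o(r^2)$.

### Lower bound

We put both sources of error into one prior, independently, so that their risks add.

Apply Lemma 6 with $u=h-(1-\eta)\beta$, $v=h+(1-\eta)\beta$, $w=0$ and $\tau=2$. It gives measures with
$$\gamma:=\tfrac12\int h\,d(\mu_1-\mu_0)>(1-\eta)\beta.$$
Choose $b$ uniformly and form $\Pi_b$. Here $\lambda_*=1/L$. Let $B=\sum_{\lambda\in\Pi_b}\lambda\log\lambda$. By Lemma 8 and dominated convergence,
$$d:=\frac{\mathbb E_1B-\mathbb E_0B}2=\frac{k'}{2L}\int he^{-\eta x^2/L}d(\mu_1-\mu_0)-\frac{\log L}2(\mathbb E_1A-\mathbb E_0A)=(\gamma+o(1))\frac{k'}L.$$
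The damping also gives $\operatorname{Var}_bB=O(k)$. Consequently
$$A=A_*+O_P(\sqrt k),\qquad B=B_*+(2b-1)d+O_P(\sqrt k),$$
with deterministic $A_*=O(k/\log k)=o(n)$ and $B_*=O(k\log\log k/\log k)$.

Now put $m=(1+\eta)n$ and $J=\lfloor\eta k/3\rfloor$. Independently draw $\theta$ with density $\ell^{-1}\cos^2(\pi\theta/(2\ell))$ on $[-\ell,\ell]$, where $\ell=1/(\eta\sqrt n)$. Add one filler of weight $m(\frac12+\theta)$ and $J$ fillers of weight $m(\frac12-\theta)/J$.

With high probability there are at most $k$ weights, and always $\Lambda=m+A$. Thus (8) holds. Directly,
$$H(p)=\log\Lambda-\frac{B+m\big[\log(m/2)-\frac12\log J+\theta\log J+O(\theta^2)\big]}{\Lambda}.$$
Replace $A$ by $A_*$ and $B$ by $B_*+(2b-1)d$, and drop the $O(\theta^2)$ term. The resulting error is $O_P(\sqrt k\log n/n)$. This scale is $o(k/(n\log k))$ when $n\le k^3$, and $o(n^{-1/2})$ when $n>k^3$. Since $A_*=o(m)$ and $\log J\sim\log k$, there is a deterministic $H_*$ such that
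$$H(p)=H_*-Y+o_P(r),\qquad Y=(2b-1)\frac dm+\theta\log k,\qquad|Y|\le Cr.\tag{9}$$

Given an estimator $\hat H$ with worst-case risk $R$, simulate it as in Section 4 and project $H_*-\hat H$ onto $[-Cr,Cr]$. By (9), this estimates $Y$ with root mean squared error at most $\sqrt R+o(r)$. The projection ensures that exceptional events of probability $o(1)$ cost only $o(r)$.

The pairs $(b,F)$ and $(\theta,\text{filler counts})$ are independent, so the Bayes risks of the two terms of $Y$ add. By Lemma 8, the Bayes risk for $2b-1$ is $1-o(1)$.

The filler counts have Fisher information $m/(\frac14-\theta^2)$, and the prior on $\theta$ has Fisher information $\pi^2\eta^2n$. The van Trees inequality [GL] bounds the Bayes risk below by the reciprocal of the mean data information plus the prior information. Hence
$$(\sqrt R+o(r))^2\ge(1-o(1))\frac{d^2}{m^2}+\frac{\log^2k}{(4+o(1))m+\pi^2\eta^2n}\ge(1-O(\eta)-o(1))r^2.$$
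Letting $\eta\to0$ proves the risk formula.

For the sample complexity, take $n\sim ck/(\varepsilon\log k)$. The assumption on $\varepsilon$ gives $\log k/\sqrt n=o(\varepsilon)$. If $c>\beta$ and $\eta$ is small, our estimator has bias at most a fixed fraction less than $\varepsilon$, and standard deviation $o(\varepsilon)$. If $c<\beta$ and $\eta$ is small, (9) and the two-point principle apply. ∎

## 6. Support size: proof of Theorem 2

Put $\sigma_*=\log(1/(2\varepsilon))$ and $n_*=k\sigma_*^2/(4\log k)$. By assumption, $\sigma_*=o(\log k)$, and eventually $\sigma_*\ge c_0$ for a constant $c_0>0$.

### Upper bound

Let $\tau=(1+\eta)\sigma_*$. With $y^2=x^2-1$, define
$$G(x)=1+\frac{e^{-\tau}}2\big[(y^2-1)\cos\tau y+2y\sin\tau y\big].$$
The bracket is even in $y$, so $G\in E_\tau$. Substituting $y=it$ with $0\le t\le1$ shows that $G(0)=0$ and $0\le G\le1$ on $[-1,1]$. Since $(y^2-1)^2+4y^2=x^4$,
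$$|G(x)-1|\le\tfrac12e^{-\tau}x^2\qquad(|x|\ge1).$$

Use the pilot, with $n=(1+O(\eta))n_*$ chosen so that $\tau^2k/m\le4(1-\eta)\log k$. Put $\tilde G(x)=G(x\sqrt{k/m})$. Estimate the support size by
$$\#\{\text{heavy symbols}\}+\sum_{i\text{ light}}g_{\tilde G}(N_i).$$
Symbols outside the support contribute zero. The conditional bias is at most
$$\tfrac12e^{-\tau}\sum_ikp_i\le e^{-\eta c_0}\varepsilon k.$$
Since $k/m=O(\log k)$, (4) bounds the standard deviation by $k^{1-\eta/2+o(1)}=o(\varepsilon k)$. The estimator succeeds with high probability.

### Lower bound

Now let $\tau=(1-\eta)\sigma_*$, and fix $\rho\in(1-\eta,1)$ with $\rho^2e^{\eta c_0}>1$. The function
$$\Theta(y)=e^{i\tau y}\frac{1+iy}{1-iy}$$
has modulus one on $\mathbb R$. Let $\nu_b$ be the image, under $x=\sqrt{1+y^2}$, of the measure
$$\sum_{j\in\mathbb Z}\big((2b-1)\rho\big)^{|j|}\Theta(y)^j\,\frac{dy}{\pi(1+y^2)}.$$
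The sum is a Poisson kernel, so this measure is nonnegative.

For $j\ge1$, the function $\Theta(y)^j/(1+y^2)$ is holomorphic in the upper half-plane, with modulus at most $e^{-\tau\operatorname{Im}y}|1-iy|^{-2}$. For $|\xi|\le\tau$, (1) bounds the entire function $\cos(\xi\sqrt{1+y^2})$ there by $e^{\tau\operatorname{Im}y}$. Closing the contour shows that their product has integral zero. Negative $j$ follow by conjugation. Thus $\nu_0,\nu_1$ are probability measures on $[1,\infty)$, and $\nu_0\sim_\tau\nu_1$.

A residue at $y=i$ shows that $\int\Theta(y)^j\,dy/(\pi(1+y^2)^2)$ equals $e^{-\tau}/4$ for $j=1$. It vanishes for $j\ge2$. Therefore
$$\int x^{-2}d\nu_b=\frac12+(2b-1)\frac{\rho e^{-\tau}}2.\tag{10}$$

Form $\Pi_b$ with $\mu_b=x^{-2}\nu_b$ and $k'=\rho k$. Here $c/\log k\le\lambda_*=o(\log k)$, all weights are at least $\lambda_*$, and $\mathbb E_0A\le(\rho+o(1))k\lambda_*$. Add one filler of weight $\frac{1+\rho}2k\lambda_*-\mathbb E_0A$, which exceeds $\lambda_*$ for large $k$.

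By Lemma 8, with high probability $\rho k\lambda_*\le\Lambda\le k\lambda_*$. Every probability is then at least $1/k$. Thus (8) holds for
$$n=\lfloor\rho k\lambda_*/(1+\eta)\rfloor=(1-O(\eta))n_*.$$

It remains to check that the damping preserves the gap (10). Write $e^{-tx^2}=\mathbb E\cos(\Xi x)$, where $\Xi\sim N(0,2t)$. For $0<t\le\eta\lambda_*$,
$$\Big|\int e^{-tx^2}d(\nu_1-\nu_0)\Big|\le2\,\mathbb P(|\Xi|>\tau)\le4e^{-\tau^2/(4t)}\le\frac4k.$$
Since $x^{-2}e^{-\eta\lambda_*x^2}=x^{-2}-\int_0^{\eta\lambda_*}e^{-tx^2}dt$, the expected numbers of weights differ by
$$\rho^2ke^{-\tau}+O(\lambda_*)\ge(\rho^2e^{\eta c_0}-o(1))\,2\varepsilon k.$$
Their fluctuations are $O_P(\sqrt k)=o_P(\varepsilon k)$. Apply the two-point principle and let $\eta\to0$. ∎

## 7. Rényi entropy: proof of Theorem 3

Let $u,v,w$ be as in the table, and put $K=k^{\max(1,1/\alpha)}$.

**The constant is finite and positive.** For a suitable $a$, the function $v+aw-u$ has a positive lower bound. Take $a=0$ for $\alpha<1$, $a=2\varepsilon$ for $\alpha=1$, and a small $a>0$ for $\alpha>1$. Then (2) shows that $\sigma_\alpha(\varepsilon)<\infty$.

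Suppose there were solutions with types tending to zero. The compactness argument of Lemma 6 would give a solution of type zero, which by (1) is an even polynomial. No even polynomial has the required growth, namely $|x|^{2\alpha}$ with noninteger $\alpha$, or $x^2\log x^2$. Hence $\sigma_\alpha(\varepsilon)>0$.

It now suffices to consider sequences with $n\log k/K\to\sigma^2/4$, where $\sigma>0$.

### Lower bound

Suppose $\sigma<\tau<\sigma_\alpha(\varepsilon)$. Take $\mu_0,\mu_1$ from Lemma 6 and form $\Pi_b$.

If $\alpha\ge1$, use no fillers. We have $\int x^2d\mu_b=1$, so (7) gives $\Lambda=(1+o_P(1))\lambda_*k'$ and
$$H_\alpha(p)=\log k'+o_P(1)-\begin{cases}\int h\,d\mu_b,&\alpha=1,\\[1mm] \frac1{\alpha-1}\log\int x^{2\alpha}d\mu_b,&\alpha>1.\end{cases}$$
If $\alpha<1$, add one filler of weight $\lambda_*(k')^{1/\alpha}$. It carries a fraction $1-o_P(1)$ of $\Lambda$, and
$$H_\alpha(p)=\frac1{1-\alpha}\log\Big(1+\int x^{2\alpha}d\mu_b\Big)+o_P(1).$$

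In each case, the inequality $\int u\,d\mu_1>\int v\,d\mu_0$ says that the two entropy centres differ by more than $2\varepsilon$. There are at most $k$ weights with high probability, and
$$\Lambda/n\to(\tau/\sigma)^2(1+\eta)^{-3-\max(1,1/\alpha)}$$
in probability. For small $\eta$, (8) holds and the two-point principle applies.

### Upper bound

Suppose $\sigma>\sigma_\alpha(\varepsilon)$, and take a solution $u\le G\le v+aw$ of type less than $\sigma$. We first make both inequalities strict by a fixed margin.

If $\alpha\ge1$, evaluation at zero gives $a\ge0$. In fact $a>0$, because no even entire function lies between $u$ and $v$ near zero. For $c>1$, put
$$G_c(x)=c^{-2\alpha}G(cx)+\begin{cases}\kappa(1-c^{-2\alpha}),&\alpha<1,\\-x^2\log c^2,&\alpha=1,\\0,&\alpha>1.\end{cases}$$
Substitution gives $u\le G_c\le v+ac^{2-2\alpha}w-2\delta$, where
$$2\delta=(1-\kappa)(1-c^{-2\alpha})\ \text{ if }\alpha<1,\qquad 2\delta=ac^{-2\alpha}(c^2-1)\ \text{ if }\alpha\ge1.$$
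Take $c$ close to one, add $\delta$, and rename. We obtain $\tau<\sigma$, $\delta>0$ and $G\in E_\tau$ with
$$u+\delta\le G\le v+aw-\delta.\tag{11}$$

Use the pilot, with $\eta$ so small that $\tau^2K/m\le4(1-\eta)\log k$ eventually. Put $x_i=\sqrt{Kp_i}$, $\hat x_i=\sqrt{K\hat p_i}$ and $\tilde G(x)=G(x\sqrt{K/m})$. Define $Y=k^{-1}\sum_{i\le k}y_i$, where $y_i=g_{\tilde G}(N_i)$ for light symbols. By (4), the light terms contribute $k^{-1}\sum_{\rm light}G(x_i)+o_P(1)$. For heavy symbols, $x_i\to\infty$ uniformly, and we choose $y_i$ as follows.

*Case $\alpha\ge1$.* If $\alpha>1$, take $y_i=\sqrt\kappa\,\hat x_i^{2\alpha}$. For large $k$ this lies between the two bounds in (11), evaluated at $x_i$. If $\alpha=1$, take $y_i=u(\hat x_i)+\delta$. The value $u(x_i)+\delta$ lies between those bounds, and the pilot accuracy gives
$$k^{-1}\sum_{\rm heavy}|u(\hat x_i)-u(x_i)|=O(1/\log k).$$
Since $\sum_iw(x_i)=0$, with high probability
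$$k^{-1}\sum_iu(x_i)\le Y\le k^{-1}\sum_iv(x_i).$$
For $\alpha=1$, this says $Y\in[\log k-H-2\varepsilon,\ \log k-H]$. For $\alpha>1$, it says $Y/(k^{\alpha-1}\sum p_i^\alpha)\in[\kappa,1]$. Either statement confines $H_\alpha$ to a known interval of length $2\varepsilon$, and we output its midpoint.

*Case $\alpha<1$.* Take $y_i=G(0)$ for heavy symbols, and split $P=\sum p_i^\alpha$ as $P_{\rm light}+P_{\rm heavy}$. By (11),
$$\kappa(1+P_{\rm light})+\delta-o_P(1)\le Y\le1+P_{\rm light}-\delta+o_P(1).$$
The light symbols have total probability at most $k\log^7k/n=o(1)$, so $t:=P_{\rm heavy}-1\ge-o(1)$. Hence
$$Y'=\sqrt\kappa\Big(\sum_{\rm heavy}\hat p_i^\alpha-1\Big)\in[\kappa t-o(1),\ t+o(1)].$$
Thus $\kappa P\le Y+Y'\le P$ with high probability. This again determines $H_\alpha$ to within $\varepsilon$. ∎

## 8. General properties: proofs of Theorem 4 and Corollary 5

The relation $\sim_\sigma$ is closed, because it is defined by test functions in $S_\sigma$, which are continuous on $[0,\infty]$. So the maximum defining $e_T(\sigma)$ is attained.

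### Upper bound

Let $\psi\in S_\tau$ with $\tau<\sigma$. Poissonize with $m=(1-\eta)n$, choosing $\eta$ so that $\tau^2k/m\le4(1-\eta)\log k$ eventually. Put $G(x)=\psi(x\sqrt{k/m})$. Both $G$ and $x^2G$ are bounded uniformly in $k$. The two bounds of Lemma 7 therefore give, for every $i$,
$$\mathbb Eg_{x^2G}(N_i)^2\le mp_i\,k^{1-\eta+o(1)}.$$
Hence $m^{-1}\sum_ig_{x^2G}(N_i)$ has mean $\int\psi\,d\nu_p$ and variance $o(1)$, uniformly over all $p$. Unseen symbols contribute zero to this sum.

Choose $\psi_1,\psi_2,\ldots\in\bigcup_{\tau<\sigma}S_\tau$ whose integrals determine the relation $\sim_\sigma$. For example, let their Fourier transforms be symmetrized bumps inside $(-\sigma,\sigma)$ with rational centres and widths.

Fix $\varepsilon>e_T(\sigma)$. By compactness there are $l$ and $\delta>0$ such that, for $\nu,\nu'\in\mathcal K$,
$$\max_{j\le l}\Big|\int\psi_j\,d(\nu-\nu')\Big|\le2\delta\quad\Longrightarrow\quad|T(\nu)-T(\nu')|<2\varepsilon.$$
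Estimate these $l$ integrals, using one sufficiently small $\eta$. Output the midpoint of the range of $T$ over the measures in $\mathcal K$ that fit all the estimates to within $\delta$. With high probability this set contains $\nu_p$, and then the error is at most $\varepsilon$.

### Lower bound

Fix $0<\varepsilon<e_T(\sigma)$, and choose $\nu_0\sim_\sigma\nu_1$ in $\mathcal K$ with $T(\nu_1)-T(\nu_0)>2\varepsilon$. Push both measures forward by
$$x\mapsto\sqrt{\rho x^2+1-\rho},$$
with $\rho<1$ close enough to one to preserve this inequality. The map preserves each choice of $\mathcal K$; for the support constraint, use the convexity of $1/t$.

The function $\cos(\xi\sqrt{\rho x^2+1-\rho})$ is bounded on $\mathbb R$ and has type $|\xi|\sqrt\rho$. By Section 2, the new measures satisfy $\nu_0\sim_\tau\nu_1$ with $\tau=\sigma/\sqrt\rho>\sigma$. They are supported away from zero. They have equal mass at infinity because $\hat\nu_0(0)=\hat\nu_1(0)$.

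Form $\Pi_b$ with $\mu_b=x^{-2}\nu_b$ on $[0,\infty)$. Add one filler of weight $\lambda_*k'\nu_0(\{\infty\})$, omitting it if this is zero. By (7), $\Lambda=(1+o_P(1))\lambda_*k'$, and $\nu_p$ converges weakly in probability to the dilation of $\nu_b$ by $\sqrt{1+\eta}$.

The class constraints hold with high probability. If $\int x^{-2}d\nu_b\le1$, there are at most $k$ weights. If $\nu_b$ is supported on $[1,\infty]$, every probability is at least $\lambda_*/\Lambda\ge1/k$.

Finally, $\Lambda/n\to(\tau/\sigma)^2(1+\eta)^{-4}$ in probability. For small $\eta$, (8) holds and the two limiting values of $T$ still differ by more than $2\varepsilon$. The two-point principle proves Theorem 4. ∎

### Proof of Corollary 5

Let $D$ be the number of distinct symbols in the $k$ future draws. Then $|U-D|\le n=o(k)$, and the Efron–Stein inequality gives $\operatorname{Var}D\le k$. Also $0\le e^{-kp_i}-(1-p_i)^k\le p_i$ for $k\ge2$. Hence, uniformly in $p$,
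$$U/k=\int\varphi\,d\nu_p+o_P(1),\qquad\varphi(x)=\frac{1-e^{-x^2}}{x^2}.$$

Apply Theorem 4 with $\mathcal K=\mathcal P$ and $T(\nu)=\int\varphi\,d\nu$. We have
$$e_T(\sigma)=\max\Big\{\int\varphi\,d\omega:\ \|\omega\|\le1,\ \hat\omega=0\text{ on }[-\sigma,\sigma]\Big\}.$$
In one direction, take $\omega=(\nu-\nu')/2$ restricted to $[0,\infty)$. In the other, complete $2\omega^+$ and $2\omega^-$ to probability measures by atoms at infinity.

By Hahn–Banach, this maximum equals $\operatorname{dist}(\varphi,S_\sigma)$, which is at least $\operatorname{dist}(\varphi,E_\sigma)$. The reverse inequality holds because every such $\omega$ annihilates the bounded members of $E_\sigma$. ∎
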